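\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\lk}{\operatorname{lk}}

\title{Fibered knots that need deplumbing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harer proved that every fiber surface in $S^3$ is built from a disk by Hopf plumbing, deplumbing and twisting, and asked whether one of the last two operations is redundant. Giroux and Goodman removed twisting. We show that deplumbing cannot be removed.

First, for every $g\geq 2$, we construct infinitely many fibered knots of genus $g$ whose fiber surfaces admit neither a deplumbing nor a nontrivial twisting. They are lifts of braid axes to double covers branched over unknotted closed braids.

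Then we give links with the same property whose fibers are $3$-punctured disks. No example has a smaller first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

In 1982, Harer \cite{Ha} found three operations which produce every fiber surface in $S^3$ from a disk. We begin by recalling them. The \emph{framing} $\fr(c)$ of a simple closed curve $c$ in an oriented surface $F\subset S^3$ is the linking number of $c$ with a parallel copy of $c$ in $F$.
\begin{itemize}
\item \emph{Plumbing} glues a positive or negative Hopf band to a fiber surface along a neighborhood of a proper arc. We say that the result has a \emph{Hopf summand}.
\item \emph{Deplumbing} is the inverse operation.
\item \emph{Twisting} uses a curve $c\subset F$ which is unknotted in $S^3$, and a sign $\delta=\pm1$ with $\fr(c)+\delta=\pm1$. It is $(\fr(c)+\delta)$-surgery on $c$, and it changes the monodromy by one Dehn twist along $c$. Thus $\fr(c)\in\{0,\pm2\}$. The case $\fr(c)=0$ is due to Stallings \cite{St}.
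\end{itemize}

Harer asked whether deplumbing or twisting can be left out (see also the introduction of \cite{MeMo}). The following is known.
\begin{itemize}
\item Melvin and Morton \cite{MeMo} showed that they cannot both be left out. One example is the $(2,1)$-cable of the trefoil; see also \cite{BEV}.
\item Giroux and Goodman \cite{GG} proved that twisting can be left out.
\item Baader and Misev \cite{BaMi} showed that, in the absence of twisting, the number of deplumbings needed is unbounded. Their examples are themselves produced by twisting. Tagami \cite{Ta} continued this study using the Hopf invariant.
\item Rogers \cite{Ro} showed that all genus zero fiber surfaces with three boundary components are related by twistings.
\item Lines \cite{Li} studied the analogous operations for high-dimensional knots.
\end{itemize}

To our knowledge, the other half of Harer's question has remained open.

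\begin{question}[Harer]\label{q.main}
Can every fiber surface in $S^3$ be obtained from a disk by plumbing and twisting alone?
\end{question}

The answer is no, even for knots.

\begin{theorem}\label{t.main}
For every $g\geq2$ there are infinitely many fibered knots of genus $g$ in $S^3$ whose fiber surfaces cannot be obtained from a disk by plumbing and twisting. They can be chosen strongly quasipositive, with the same Seifert form as a plumbing of positive Hopf bands.
\end{theorem}

The last clause shows that the Seifert form alone cannot detect these examples. For links there are smaller examples, which are detected by linking numbers.

\begin{proposition}\label{p.links}
There are infinitely many four-component fibered links of genus zero in $S^3$ whose fiber surfaces cannot be obtained from a disk by plumbing and twisting.
\end{proposition}

Both statements are sharp. A fiber surface with first Betti number at most $2$ is a disk, a Hopf band, the fiber of a trefoil or of the figure-eight knot, or one of the surfaces in \cite{Ro}. All of these arise by plumbing and twisting.

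Our method has parallels in Yu's work on Hirsch foliations \cite{Yu}. Yu controls a punctured disk fibration through the homology classes of its boundary curves. He passes to a cyclic cover of a braid exterior to reach an unknotted closed braid in $S^3$, and he uses Bennequin's inequality as an obstruction. We proceed as follows; no theorem of \cite{Yu} is needed.
\begin{itemize}
\item We start from unknotted closed braids and take the double cover branched over the braid. The axis lifts to a fibered knot, as in Goldsmith \cite{Go}.
\item Bennequin's inequality rules out twisting along curves of framing $0$ or $2$. A computation in homology modulo $3$ rules out framing $-2$.
\item We then remove all Hopf summands, without changing the action on homology, by iterating an exchange move of Birman and Menasco \cite{BiMe}. This step is modeled on Morton's unknotted braid which admits no destabilization \cite{Mo}.
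\end{itemize}
The knot from which the iteration starts is a Coxeter link of a complete graph in the sense of Hironaka \cite{Hi}. Proposition \ref{p.links} uses only the homology classes of boundary curves.

\section{Preliminaries}

We write $\langle\cdot,\cdot\rangle$ for the intersection form of an oriented surface $F$, and $T_v$ for the right-handed Dehn twist along $v$. So $T_v(x)=x+\langle v,x\rangle v$ in homology. Maps are composed from right to left. The exterior of a link with monodromy $\varphi$ is $F\times[0,1]/(x,1)\sim(\varphi(x),0)$. The core of the positive Hopf band has framing $-1$.

Arcs are properly embedded, and isotopies may slide their ends along $\partial F$. Two arcs or curves \emph{cross} if they cannot be isotoped apart. Otherwise one \emph{misses} the other.

\begin{definition}
A \emph{twisting curve} in a fiber surface $F$ is a simple closed curve which does not bound a disk in $F$, is unknotted in $S^3$, and has framing $0$ or $\pm2$. We call $F$ \emph{rigid} if it is not a disk, has no Hopf summand, and contains no twisting curve.
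\end{definition}

\begin{lemma}\label{l.rigid}
A rigid fiber surface cannot be obtained from a disk by plumbing and twisting.
\end{lemma}

\begin{proof}
Suppose that $F$ is so obtained and is not a disk. Discard all twistings along curves which bound disks in the surface, since they change nothing. If the last step is a plumbing, then $F$ has a Hopf summand.

Otherwise the last step is a twisting along a twisting curve $c'$ of a surface $F'$. The surgery slope meets the surface slope once. Hence the copy $c\subset F$ of $c'$ is isotopic to the core of the surgery solid torus. So $c$ and $c'$ have the same exterior, and $c$ is unknotted. Both $|\fr(c)|$ and $|\fr(c')|$ equal the intersection number of the surface slope with the slope bounding a disk in this exterior. Thus $c$ is a twisting curve in $F$.
\end{proof}

\begin{lemma}\label{l.hopf}
Suppose that $F$ has a Hopf summand. Then there are a curve $v\subset F$ with $\fr(v)=\pm1$ and an arc $\alpha$ meeting $v$ once such that $\varphi(\alpha)=T_v^{\pm1}(\alpha)$. In particular, $\varphi(\alpha)$ misses $\alpha$.
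\end{lemma}

\begin{proof}
Let $v$ be the core of the Hopf band and $\alpha$ the cocore of the new $1$-handle. By \cite{St}, we may write $\varphi=T_v^{\pm1}\varphi'$ with $\varphi'$ supported away from $\alpha$. The arc $T_v^{\pm1}(\alpha)$ can be drawn so that it meets $\alpha$ only at its ends. Sliding the ends separates the two arcs.
\end{proof}

When $\partial F$ is connected, we identify $H_1(F)$ with $H_1(F,\partial F)$. We put $h=\varphi_*$ and
$$W(x)=\langle x,hx\rangle .$$
This quadratic form is $h$-invariant. The arc of Lemma \ref{l.hopf} has $W(\alpha)=\pm1$. The next lemma is classical.

\begin{lemma}\label{l.framing}
The Seifert form of a fibered knot is determined by $h$. The map $h-1$ is invertible, and a curve in the class $hx-x$ has framing $W(x)$.
\end{lemma}

\begin{proof}
Write $x^\pm$ for the push-offs of a cycle $x$. The fibration gives a homology from $x^+$ to $(hx)^-$ in the complement of $F$. Also $\lk(x^+,y)-\lk(x^-,y)=\epsilon\langle x,y\rangle$ for a universal sign $\epsilon$. Therefore
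$$\lk((hx-x)^-,y)=\epsilon\langle x,y\rangle\qquad\text{for all }x,y.$$
Since the intersection form is unimodular, $h-1$ is invertible and determines the Seifert form. Now take $y=hx-x$. The core of a Hopf band in the fiber of the right-handed trefoil shows that $\epsilon=1$.
\end{proof}

\begin{lemma}\label{l.bennequin}
Suppose that the monodromy of a fibered knot in $S^3$ is a product of right-handed Dehn twists along nonseparating curves. Then the knot is strongly quasipositive. If a curve $c$ in its fiber $F$ is unknotted in $S^3$ and does not bound a disk in $F$, then $\fr(c)\leq-1$.
\end{lemma}

\begin{proof}
The open book supports a Stein fillable, hence tight, contact structure \cite{Gi}. A fibered knot in $S^3$ which supports the tight structure is strongly quasipositive, and its fiber is a quasipositive surface \cite{He}. Every $\pi_1$-injective subsurface of a quasipositive surface is quasipositive \cite{Ru}.

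So an annular neighborhood $A$ of $c$ in $F$ is a braided surface made of $m$ disks and $m$ positive bands, for some $m$. Its boundary is a closed $m$-braid of exponent sum $m$. The two components are unknots with linking number $-\fr(c)$. Let them have $m_i$ strands and exponent sums $e_i$ $(i=1,2)$. Bennequin's inequality \cite{Ben} gives $e_i\leq m_i-1$. Hence
$$m=e_1+e_2-2\fr(c)\leq m-2-2\fr(c).\qedhere$$
\end{proof}

Finally we recall annular projections. Fix a surface $F$ of genus at least $2$ with connected boundary. Below, $c$ and $c'$ are essential nonperipheral curves, and $x,y$ are such curves or essential arcs. If $x$ and $y$ cross $c$, let $d_c(x,y)$ be the diameter of the union of their projections to the curve graph of the annular cover of $c$. This quantity is symmetric, satisfies the triangle inequality, and is invariant under homeomorphisms of $F$.

\begin{proposition}\label{p.proj}
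There is a constant $C$, depending only on $F$, such that the following hold whenever the terms are defined.
\begin{enumerate}
\item If $x$ misses $y$, then $d_c(x,y)\leq C$.
\item $d_c(x,T_c^n(x))\geq|n|-C$.
\item If $c$ crosses $c'$, then $\min\{d_c(x,c'),d_{c'}(x,c)\}\leq C$.
\item For fixed $x$ and $y$, there are only finitely many $c$ with $d_c(x,y)>C$.
\end{enumerate}
\end{proposition}

Items 1 and 2 are in Masur--Minsky \cite[Section 2.4]{MaMi}. Item 3 is Behrstock's inequality \cite{Beh}; see \cite{Ma} for the version for multicurves. Item 4 is in \cite[Section 5]{BBF}. To obtain items 3 and 4 for an arc $x$, replace $x$ by the interior boundary of a regular neighborhood of $x\cup\partial F$. This multicurve misses $x$ and crosses exactly the same curves as $x$. By item 1, the replacement only changes the constant.

\section{Proof of Theorem \ref{t.main}}

\subsection{Unknotted braids and their double covers}

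Fix $g\geq2$ and put $r=2g$. We use the following notation.
\begin{itemize}
\item $D$ is a round disk. The marked points $p_0,p_1,\dots,p_r$ are the vertices of a concentric regular polygon in its interior, in counterclockwise order.
\item For $1\leq i\leq r$, $e_i$ is the chord $p_0p_i$, and $s_i$ is the right-handed half twist along $e_i$. The radial segment from $p_i$ to $\partial D$ is $f_i$.
\item $\bar b$ is the image of $f_2$ under the right-handed half twist along the side $p_1p_2$.
\item $\bar a$ is the image of $f_4$ under the right-handed half twist along the side $p_3p_4$.
\end{itemize}
The arcs $\bar a$ and $\bar b$ are disjoint, and each joins a marked point to $\partial D$. The arc $\bar a$ is disjoint from $e_1,e_2$, and $\bar b$ is disjoint from $e_3,\dots,e_r$.

Removing a regular neighborhood of $\partial D\cup\bar a\cup\bar b$ from $D$ leaves a disk with $2g-1$ marked points. Let $\bar c$ be its boundary, and let $\tau$ be the right-handed Dehn twist along $\bar c$. Define braids on $2g+1$ strands by
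$$\beta_n=(s_1s_2)\,\tau^{2n}\,(s_3\cdots s_r)\,\tau^{-2n}\qquad(n\geq0).$$

\begin{lemma}\label{l.unknot}
The closure of $\beta_n$ is the unknot.
\end{lemma}

\begin{proof}
The closure of $\beta_0$ bounds a braided surface with one disk for each $p_i$ and one band for each $e_i$. The chords $e_i$ form a tree, so this surface is a disk.

For general $n$, choose coordinates on $D$ in which the marked points lie in a row, with $\bar b$ leading left from the first point and $\bar a$ leading right from the last. Then $s_1s_2$ does not involve the last strand, and $s_3\cdots s_r$ does not involve the first. The braid $\tau$ is the full twist on the middle strands.

Consequently the closure of $\beta_0$ consists of two tangles, joined by two bundles of $2g-1$ parallel strands. One tangle is the box $s_1s_2$ with the first strand closed up. The other is the box $s_3\cdots s_r$ with the last strand closed up. Rotating one tangle through a full turn inserts $\tau$ in one bundle and $\tau^{-1}$ in the other. This is the exchange move of \cite{BiMe}. Repeating it $2n$ times gives the closure of $\beta_n$.
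\end{proof}

Let $F\to D$ be the double cover branched at the marked points. The surface $F$ has genus $g$ and connected boundary. Denote the preimages of $e_i,f_i,\bar a,\bar b,\bar c$ by $v_i,\alpha_i,a,b,c$.
\begin{itemize}
\item Each $v_i$ is a nonseparating curve, and $s_i$ lifts to $T_{v_i}$.
\item $\alpha_i$, $a$ and $b$ are arcs.
\item $c$ is a single curve, since $\bar c$ encloses an odd number of branch points. It bounds a subsurface $Z$ of genus $g-1$ which is disjoint from $a\cup b\cup\partial F$. The braid $\tau^2$ lifts to $T_c$.
\end{itemize}
Put
$$P=T_{v_1}T_{v_2},\qquad Q=T_{v_3}\cdots T_{v_r},\qquad \varphi_n=P\,T_c^{n}\,Q\,T_c^{-n}.$$
Note that $P(a)=a$ and $Q(b)=b$.

By Lemma \ref{l.unknot}, the double cover of $S^3$ branched over the closure of $\beta_n$ is $S^3$. The braid axis lifts to a fibered knot $K_n$ of genus $g$ with monodromy $\varphi_n$. We denote its fiber surface by $F_n$. The surface $F_0$ is a plumbing of positive Hopf bands with cores $v_1,\dots,v_r$.

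\subsection{Homology and twisting curves}

Since $c$ separates $F$, the map $h=(\varphi_n)_*=(PQ)_*$ does not depend on $n$. Neither does the form $W$. Let $U\subset H_1(F;\mathbb Q)$ be the span of $a$ and $b$.

\begin{lemma}\label{l.homology}
\begin{enumerate}
\item $W(x)\equiv0$ or $-1\pmod 3$ for every $x\in H_1(F)$.
\item The classes $a,b$ are primitive and independent, and $W(a)=W(b)=-7$. Also $W(\alpha_1)=-1$.
\item $U\cap PU=\mathbb Qa$, and $U\cap QU=U\cap Q^{-1}U=\mathbb Qb$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curves $v_i$ meet only at the preimage of $p_0$, where their directions turn counterclockwise as $i$ increases. We can therefore orient the curves and arcs so that
$$\langle v_i,v_j\rangle=1\quad(i<j),\qquad\langle v_i,\alpha_j\rangle=\delta_{ij}.$$
The $v_i$ form a basis of $H_1(F)$. We use the integers $\lambda_i=\langle v_i,x\rangle$ as coordinates of a class $x$, and write $\lambda(x)=(\lambda_1,\dots,\lambda_r)$.

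Apply $T_{v_r},\dots,T_{v_1}$ to $x$ in this order. This gives $hx-x=\sum\xi_iv_i$, where
\begin{equation}\label{e.xi}
\xi_i=\lambda_i+\sum_{j>i}\xi_j.
\end{equation}
Hence
\begin{equation}\label{e.W}
W(x)=-\sum_i\lambda_i\xi_i=-\sum_i\xi_i^2+\sum_{i<j}\xi_i\xi_j\equiv-\Big(\sum_i\xi_i\Big)^2\pmod 3.
\end{equation}
This proves item 1.

The side $p_1p_2$ lifts to a curve $y$ which meets $\alpha_1$ and $\alpha_2$ once each. It is disjoint from the other $\alpha_i$ and from $v_3$. So $y=\pm(v_1-v_2)$ in homology, and $b=T_y(\alpha_2)=\alpha_2-v_1+v_2$. In the same way $a=\alpha_4-v_3+v_4$. Thus
$$\lambda(b)=(1,2,0,\dots,0),\qquad\lambda(a)=(0,0,1,2,0,\dots,0).$$
By (\ref{e.xi}), $(\xi_1,\xi_2)=(3,2)$ for $b$, and $(\xi_3,\xi_4)=(3,2)$ for $a$. For $\alpha_1$ we have $\xi_1=1$. Now (\ref{e.W}) gives item 2.

The same computation gives $Pb-b=3v_1+2v_2$ and $Qa-a=3v_3+2v_4$. The first two coordinates of these classes are $(2,-3)$ and $(5,5)$ respectively. The first two coordinates of any element of $U$ are proportional to $(1,2)$. So $Pb\notin U$ and $Qa\notin U$. Since $Pa=a$ and $Qb=b$, item 3 follows.
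\end{proof}

\begin{corollary}\label{c.notwist}
For every $n$, the knot $K_n$ is strongly quasipositive and has the same Seifert form as $K_0$. The surface $F_n$ contains no twisting curve.
\end{corollary}

\begin{proof}
The monodromy $\varphi_n$ is the product of right-handed Dehn twists along $v_1$, $v_2$, $T_c^n(v_3),\dots,T_c^n(v_r)$. By Lemma \ref{l.bennequin}, $K_n$ is strongly quasipositive and any twisting curve has framing $-2$. By Lemma \ref{l.framing}, the Seifert form does not depend on $n$, and every framing is a value of $W$. But $-2\equiv1\pmod3$ is not a value of $W$, by Lemma \ref{l.homology}.
\end{proof}

\subsection{Hopf summands}

For each $n$, define curves $c_j$ $(j\in\mathbb Z)$ by
$$c_0=c,\qquad c_1=P(c),\qquad c_{j+2}=\varphi_n(c_j).$$

\begin{lemma}\label{l.chain}
There is a constant $C_1$, independent of $n$, such that the following hold for all $j$.
\begin{enumerate}
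\item $c_j$ crosses $c_{j+1}$, and $d_{c_j}(c_{j-1},c_{j+1})\geq n-C_1$.
\item An arc $\alpha$ with $W(\alpha)=\pm1$ crosses at least one of $c_j$ and $c_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use rational homology. The arcs $a,b$ are disjoint from $Z$, so a dimension count gives $U=H_1(Z)^\perp$.

We first show that $c$ crosses $P(c)$. Otherwise, after an isotopy, $Z$ and $P(Z)$ are nested or disjoint. If they are nested, they have the same homology, since they have the same genus. Then $U=PU$. If they are disjoint, $U\cap PU$ is the orthogonal complement of the symplectic subspace $H_1(Z)\oplus H_1(P(Z))$. In both cases $U\cap PU$ has even dimension, contrary to Lemma \ref{l.homology}. The same argument shows that $c$ crosses $Q(c)$. Hence $c$ also crosses $P^{-1}(c)$ and $Q^{-1}(c)$.

Directly from the definitions,
\begin{align*}
(c_{-1},c_0,c_1)&=(T_c^nQ^{-1}(c),\ c,\ P(c)),\\
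P^{-1}(c_0,c_1,c_2)&=(P^{-1}(c),\ c,\ T_c^nQ(c)).
\end{align*}
By item 2 of Proposition \ref{p.proj}, item 1 holds for $j=0,1$ with
$$C_1=C+\max\{d_c(Q^{-1}(c),P(c)),\ d_c(P^{-1}(c),Q(c))\}.$$
Applying powers of $\varphi_n$ gives item 1 for all $j$.

Since $W$ is $h$-invariant, it suffices to prove item 2 for $j=0$ and $j=-1$. An arc which misses $c$ can be isotoped off $Z$, so its class lies in $U$. If $\alpha$ misses $c_0$ and $c_1$, its class lies in $U\cap PU$. It is then an integer multiple of $a$. If $\alpha$ misses $c_{-1}$ and $c_0$, its class lies in $U\cap Q^{-1}U$. It is then an integer multiple of $b$. In both cases $7$ divides $W(\alpha)$.
\end{proof}

The next proof is a standard use of Behrstock's inequality along a chain of curves; compare \cite{BBF}.

\begin{lemma}\label{l.far}
Suppose that $n-C_1>3C$. For every arc $\alpha$ with $W(\alpha)=\pm1$ there is an index $k$ such that $\alpha$ and $\varphi_n(\alpha)$ both cross $c_k$, and
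$$d_{c_k}(\alpha,\varphi_n(\alpha))\geq n-C_1-2C.$$
\end{lemma}

\begin{proof}
Let $x$ be an arc or a curve. Call $x$ \emph{early at $j$} if it crosses $c_j$ and $d_{c_j}(x,c_{j-1})\leq C$. Call $x$ \emph{late at $j$} if it crosses $c_j$ and $d_{c_j}(x,c_{j+1})\leq C$. By Lemma \ref{l.chain} and the triangle inequality,
\begin{equation}\label{e.far}
d_{c_j}(x,y)\geq n-C_1-2C>C\qquad\text{if $x$ is early and $y$ is late at $j$.}
\end{equation}
In particular nothing is both early and late at $j$.

Suppose that $x$ crosses $c_j$ and is not late at $j$. Then $d_{c_j}(x,c_{j+1})>C$. By item 1 of Proposition \ref{p.proj}, $x$ crosses $c_{j+1}$. By item 3 of that proposition, $x$ is early at $j+1$. Hence if $x$ is early at $j$, it is early at all larger indices. By symmetry, if $x$ is late at $j$, it is late at all smaller indices.

The curve $c_l$ is early at $l+1$ and late at $l-1$. So it is early at all $j>l$ and late at all $j<l$. In particular the curves $c_j$ cross pairwise, and are distinct.

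Now consider $\alpha$. If $\alpha$ misses $c_j$, then it crosses $c_{j-1}$ and $c_{j+1}$ by Lemma \ref{l.chain}. By item 1 of Proposition \ref{p.proj}, it is then late at $j-1$ and early at $j+1$. Together with the case in which $\alpha$ crosses $c_j$, this shows:
\begin{itemize}
\item if $\alpha$ is not late at $j$, then it is early at $j+1$;
\item if $\alpha$ is not early at $j$, then it is late at $j-1$.
\end{itemize}

The arc $\alpha$ is not early at every index. Otherwise (\ref{e.far}) would give $d_{c_j}(\alpha,c_0)>C$ for all $j<0$, contrary to item 4 of Proposition \ref{p.proj}. Similarly $\alpha$ is not late at every index, so it is early at some index. It follows that there is a least index $k$ at which $\alpha$ is early.

Since $\alpha$ is not early at $k-1$, it is late at $k-2$. As $\varphi_n$ shifts the indices by $2$, the arc $\varphi_n(\alpha)$ is late at $k$. Now apply (\ref{e.far}).
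\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $n>C_1+3C$. Suppose that $F_n$ has a Hopf summand. By Lemma \ref{l.hopf}, there is an arc $\alpha$ with $W(\alpha)=\pm1$ which misses $\varphi_n(\alpha)$. Lemma \ref{l.far} gives $d_{c_k}(\alpha,\varphi_n(\alpha))>C$ for some $k$. This contradicts item 1 of Proposition \ref{p.proj}.

So $F_n$ has no Hopf summand. By Corollary \ref{c.notwist} it is rigid, and by Lemma \ref{l.rigid} it cannot be obtained from a disk by plumbing and twisting. Corollary \ref{c.notwist} also gives the last sentence of the theorem.

It remains to see that the $K_n$ represent infinitely many knot types. Put
$$\rho(\varphi_n)=\min_\alpha\ \sup_\gamma\ d_\gamma(\alpha,\varphi_n(\alpha)).$$
Here $\alpha$ ranges over the arcs with $W(\alpha)=\pm1$, and $\gamma$ over the curves crossing both $\alpha$ and $\varphi_n(\alpha)$. The arc $\alpha_1$ is admissible, so $\rho(\varphi_n)$ is finite by item 4 of Proposition \ref{p.proj}. It is a conjugacy invariant of the monodromy, hence an invariant of the oriented knot $K_n$. By Lemma \ref{l.far}, it tends to infinity with $n$.
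\end{proof}

\begin{remark}
For $g=2$, formula (\ref{e.xi}) gives the characteristic polynomial $t^4+7t^3-15t^2+7t+1$ for $h$. It is irreducible, not cyclotomic, and not a polynomial in a higher power of $t$. By the homological criterion in \cite{CB}, every $\varphi_n$ is pseudo-Anosov. So these knots are hyperbolic.
\end{remark}

\begin{remark}
Iterated Stallings twists are covered by the theorem, since they are compositions of twistings. One could enlarge Harer's list by allowing a double Dehn twist along an unknotted curve of framing $\pm1$, with the sign that returns $S^3$. This is not a twisting in Harer's sense, and we make no claim about the enlarged list.
\end{remark}

\section{Proof of Proposition \ref{p.links}}

In this section we build explicit examples, independently of the previous section. As in \cite{Yu}, the argument is a computation with the boundary curves of a punctured disk fibration.

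\begin{proof}[Proof of Proposition \ref{p.links}]
Let $\Sigma$ be a disk with three holes. Let $d_1,d_2,d_3$ be its inner boundary curves and $d_4$ the outer one, all oriented as $\partial\Sigma$. Let $e$ be a curve enclosing $d_1$ and $d_2$. For $n\geq2$ put
$$\psi_n=T_{d_1}^{-1}\,T_{d_2}^{\,n+1}\,T_{d_3}^{-n}\,T_{d_4}^{-1}\,T_e^{2}.$$
Let $M$ be the manifold of the open book $(\Sigma,\psi_n)$. Let $N$ be the exterior of the binding, and $\mu_i$ the meridian of the $i$-th binding component.

An arc $\alpha$ from $d_i$ to $d_j$ sweeps out a square in $N$. This gives
\begin{equation}\label{e.meridian}
\mu_j-\mu_i=[\psi_n(\alpha)-\alpha]\quad\text{in }H_1(N).
\end{equation}
Taking arcs from $d_4$ to $d_1,d_2,d_3$, we obtain
$$\mu_4-\mu_i=\sum_{j=1}^3R_{ij}d_j,\qquad R=\begin{pmatrix}0&1&-1\\1&n+2&-1\\-1&-1&-n-1\end{pmatrix}.$$
The matrix $R$ presents $H_1(M)$. Direct multiplication gives
$$-R^{-1}=\Lambda=\begin{pmatrix}n^2+3n+3&-n-2&-n-1\\-n-2&1&1\\-n-1&1&1\end{pmatrix}.$$
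So $H_1(M)=0$.

The torus swept out by $e$ cuts $M$ into two pieces. Each is the product of a pair of pants with $S^1$, filled along two boundary tori. The filling slopes at $d_1$ and $d_4$ meet the $S^1$-fiber once, because the twists there have exponent $-1$. These two fillings turn each product into $T^2\times[0,1]$, and the remaining fillings give solid tori. Thus $M$ has a genus one Heegaard splitting and trivial first homology. Hence $M=S^3$.

For $i,j\leq3$, the coefficient of $\mu_j$ in the class $d_i\in H_1(N)$ is $\Lambda_{ij}$. So $\Lambda$ is the Seifert matrix of $\Sigma$ in the basis $d_1,d_2,d_3$. A simple closed curve which does not bound a disk in $\Sigma$ encloses a nonempty set $S$ of holes. Its framing is $\sum_{i,j\in S}\Lambda_{ij}$:
$$\begin{array}{c|cccccc}
S&\{2\},\{3\}&\{2,3\}&\{1\}&\{1,2\}&\{1,3\}&\{1,2,3\}\\ \hline
\fr&1&4&n^2+3n+3&n^2+n&n^2+n+2&n^2-n+1
\end{array}$$
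For $n\geq2$ none of these values is $0$ or $\pm2$. So $\Sigma$ contains no twisting curve.

Suppose that $\Sigma$ has a Hopf summand, and take $v$ and $\alpha$ as in Lemma \ref{l.hopf}. By the table, $v$ is homologous to $\pm d_2$ or $\pm d_3$. The coefficient of $\mu_1$ in its class therefore has absolute value $n+2$ or $n+1$. But (\ref{e.meridian}) shows that this class is a difference of two meridians, a contradiction.

Thus $\Sigma$ is rigid, and Lemma \ref{l.rigid} applies. The linking numbers are unbounded as $n$ grows, so we obtain infinitely many links.
\end{proof}

\begin{thebibliography}{MeMo}

\bibitem[BaMi]{BaMi} S. Baader and F. Misev, \emph{On the stabilisation height of fibre surfaces in $S^3$}, arXiv:1607.00857.

\bibitem[BEV]{BEV} K. Baker, J. Etnyre and J. Van Horn-Morris, \emph{Cabling, contact structures and mapping class monoids}, J. Differential Geom. 90 (2012).

\bibitem[Beh]{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

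\bibitem[Ben]{Ben} D. Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983).

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[BiMe]{BiMe} J. Birman and W. Menasco, \emph{Studying links via closed braids VI: a nonfiniteness theorem}, Pacific J. Math. 156 (1992).

\bibitem[CB]{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge Univ. Press, 1988.

\bibitem[Gi]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol. II.

\bibitem[GG]{GG} E. Giroux and N. Goodman, \emph{On the stable equivalence of open books in three-manifolds}, Geom. Topol. 10 (2006), 97--114.

\bibitem[Go]{Go} D. Goldsmith, \emph{Symmetric fibered links}, in Knots, groups, and 3-manifolds, Ann. of Math. Studies 84 (1975).

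\bibitem[Ha]{Ha} J. Harer, \emph{How to construct all fibered knots and links}, Topology 21 (1982), 263--280.

\bibitem[He]{He} M. Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications 19 (2010).

\bibitem[Hi]{Hi} E. Hironaka, \emph{Chord diagrams and Coxeter links}, J. London Math. Soc. 69 (2004).

\bibitem[Li]{Li} D. Lines, \emph{On odd-dimensional fibred knots obtained by plumbing and twisting}, J. London Math. Soc. 32 (1985).

\bibitem[Ma]{Ma} J. Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. 19 (2010).

\bibitem[MaMi]{MaMi} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[MeMo]{MeMo} P. Melvin and H. Morton, \emph{Fibred knots of genus 2 formed by plumbing Hopf bands}, J. London Math. Soc. 34 (1986), 159--168.

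\bibitem[Mo]{Mo} H. Morton, \emph{An irreducible 4-string braid with unknotted closure}, Math. Proc. Cambridge Philos. Soc. 93 (1983).

\bibitem[Ro]{Ro} C. Rogers, \emph{The genus zero, 3-component fibered links in $S^3$}, arXiv:2006.01341.

\bibitem[Ru]{Ru} L. Rudolph, \emph{Constructions of quasipositive knots and links III: a characterization of quasipositive Seifert surfaces}, Topology 31 (1992).

\bibitem[St]{St} J. Stallings, \emph{Constructions of fibred knots and links}, Proc. Sympos. Pure Math. 32, Part 2 (1978).

\bibitem[Ta]{Ta} K. Tagami, \emph{A note on stabilization heights of fiber surfaces and the Hopf invariants}, arXiv:2010.13344.

\bibitem[Yu]{Yu} B. Yu, \emph{Affine Hirsch foliations on $3$-manifolds}, arXiv:1604.03723.

\end{thebibliography}

\end{document}
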